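\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[OT2,T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\BSD}{\mathrm{BSD}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
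\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Birch and Swinnerton-Dyer formula for\\ infinitely many simple abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the full conjecture of Birch and Swinnerton-Dyer, including the exact formula for the order of the Tate--Shafarevich group, for infinitely many geometrically simple abelian surfaces over $\Q$, no two of which are isogenous over $\bar\Q$. They are Jacobians with real multiplication by $\Q(\sqrt5)$, obtained by deforming $J_0(23)$ with constant $2$-torsion and then twisting. A congruence carries the $2$-part of the formula from $J_0(23)$ to the whole family. The deformations and twists are chosen so that every odd prime is covered by a theorem of Skinner or of Fouquet--Wan.
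\end{abstract}

\maketitle

\section{Introduction}

Let $A/\Q$ be an abelian variety with $L(A,1)\neq0$. The conjecture of Birch and Swinnerton-Dyer predicts that $A(\Q)$ and $\Sha(A)$ are finite, and that
\begin{equation}\label{bsd}
\frac{L(A,1)}{\Omega_A}=\frac{\#\Sha(A)\cdot\prod_\ell c_\ell(A)}{\#A(\Q)\cdot\#\hat A(\Q)},
\end{equation}
where $\Omega_A$ is the real period and the $c_\ell(A)$ are the Tamagawa numbers. For quotients of $J_0(N)$, the finiteness is a theorem of Kolyvagin and Logachev \cite{KL}. The formula is harder. It has to be proved one prime at a time, and the theorems of Kato and Skinner--Urban \cite{Kato,SU} always leave out some primes, among them $2$.

For elliptic curves these difficulties have largely been overcome. The case of complex multiplication is due to Rubin and Burungale--Flach \cite{Rubin,BF}. Burungale, Skinner, Tian, and Wan \cite{BSTW} gave the first infinite families without complex multiplication, each consisting of quadratic twists of one curve. A recent preprint of OpenAI \cite{OA} announces the formula for all elliptic curves over $\Q$ of analytic rank at most one.

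Products and Weil restrictions of such curves give examples in higher dimension, but these are not geometrically simple. The first geometrically simple examples are due to Keller and Stoll \cite{KS1,KS2}. Following the numerical work of \cite{FLSSSW}, they verified the conjecture for about a hundred abelian surfaces, by a separate computation for each. As far as we know, the following has remained open.

\begin{question}\label{question}
Does the full conjecture of Birch and Swinnerton-Dyer hold for infinitely many geometrically simple abelian varieties over $\Q$ of dimension greater than $1$? Can they be taken to be pairwise non-isogenous over $\bar\Q$?
\end{question}

We show that the answer to both parts is yes.

\subsection{Admissible surfaces}
Let $K=\Q(\sqrt5)$ and let $\cO$ be its ring of integers. An \emph{RM surface} is a principally polarized abelian surface $A$ with an embedding $\cO\hookrightarrow\End(A)$ whose image is fixed by the Rosati involution. Since $2$ is inert in $K$, the group $A[2]$ is a plane over $\cO/2=\F_4$. Our basic example is $J=J_0(23)$, the Jacobian of
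\begin{equation}\label{X23}
y^2=(x^3-x+1)(x^3-8x^2+3x-7).
\end{equation}
We call an RM surface $A/\Q$ \emph{admissible} if it has good ordinary reduction at $2$ and $A[2]\simeq J[2]$ as $\F_4[G_\Q]$-modules. If $A$ is admissible, then so is its quadratic twist $A_d$ for every squarefree $d\equiv1\pmod4$. Throughout, $\p$ denotes a prime of $\cO$ and $p$ the rational prime below it.

\subsection{Main results}

\begin{theorem}\label{main}
There is an infinite sequence of genus $2$ curves over $\Q$ whose Jacobians $A^{(1)},A^{(2)},\dots$ have the following properties.
\begin{enumerate}
\item $\End_{\bar\Q}(A^{(i)})=\cO$. In particular, $A^{(i)}$ is geometrically simple.
\item The $A^{(i)}$ are pairwise non-isogenous over $\bar\Q$, and they are Zariski dense in the moduli space of RM surfaces.
\item $L(A^{(i)},1)\neq0$, $A^{(i)}(\Q)=0$, the group $\Sha(A^{(i)})$ is finite, and \eqref{bsd} holds for $A^{(i)}$.
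\end{enumerate}
\end{theorem}

Each of these geometric isomorphism classes in fact contains infinitely many examples. We obtain them from the next theorem, whose hypotheses involve neither $L$-values nor Selmer groups.

\begin{theorem}\label{twists}
Let $A$ be admissible and semistable. Suppose that for every $\p\nmid2$, the representation $A[\p]$ is irreducible and is ramified at some prime other than $p$. Then for a set of primes $q$ of positive density, $L(A_{-q},1)\neq0$ and \eqref{bsd} holds for $A_{-q}$.
\end{theorem}

At the prime $2$ we need no hypothesis beyond admissibility.

\begin{theorem}\label{two}
Let $A$ be admissible. Then $L(A,1)\neq0$ if and only if $\Sel_{2^\infty}(A)$ is finite. In that case the two sides of \eqref{bsd} have the same $2$-adic valuation.
\end{theorem}

\subsection{Methods}
Theorem \ref{two} is proved in Section \ref{sec:two} by the method of Greenberg and Vatsal \cite{GV}, who transferred the main conjecture between elliptic curves that are congruent modulo an odd prime. The method works here at $2$ because neither complex conjugation nor the Frobenius at $2$ acts on $J[2]$ by a scalar. The condition on Frobenius uses the residue field $\F_4$: it has distinct eigenvalues, which cannot happen for an ordinary elliptic curve. For $2$-adic results on elliptic curves, see \cite{Matsuno,BT,OA}.

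In Section \ref{sec:odd} we choose the twists, refining an argument of Ono and Skinner \cite{OS}. In Section \ref{sec:family} we construct many surfaces satisfying the hypotheses of Theorem \ref{twists}. For this we use the twisted Hilbert modular surfaces that Shepherd-Barron and Taylor \cite{SBT} introduced to prove modularity theorems.

The main inputs from Iwasawa theory are theorems of Kato \cite{Kato}, Skinner \cite{Skinner}, and Fouquet--Wan \cite{FW}, stated below as Theorems \ref{kato}, \ref{skinner}, and \ref{fw}. The last is the only result used in the proofs that we cite from a preprint. It is needed only at $q$ and at the good non-ordinary primes, and not for Theorem \ref{two}. Castella, Liu, and Wan \cite{CLW} have given another proof in the non-ordinary case, but for squarefree level, which our twists do not have. The only computer calculation we rely on is the verification of \eqref{bsd} for $J$ itself.

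\section{Abelian surfaces with real multiplication}\label{sec:RM}

\subsection{The formula at a prime of $\cO$}
Let $A/\Q$ be an RM surface with $\End_\Q(A)=\cO$. By \cite{RibetGL2,KW}, it corresponds to a weight $2$ newform $f$ on some $\Gamma_0(N)$, with Fourier coefficients $a_n\in\cO$. We regard $f$ as taking values in $K\otimes\CC$, and write
\[L(f,s)=\prod_\ell P_\ell(\ell^{-s})^{-1},\qquad P_\ell\in\cO[X].\]
Then $L(A,s)=\Nm L(f,s)$.

Let $\cA/\Z$ be the N\'eron model, and let $\Phi_\ell$ be its component group at $\ell$. The $\cO$-modules $\Lie(\cA)$ and $H_1(A(\CC),\Z)^+$ are free of rank one. Choose generators $v$ and $\delta$, and let $\omega$ be the $K$-valued differential dual to $v$. Then $\delta=\Omega v$ for some $\Omega\in(K\otimes\R)^\times$, and $\Omega_A=\#\pi_0(A(\R))\cdot|\Nm\Omega|$. We set
\[\Lalg(A)=L(f,1)/\Omega.\]
This lies in $K$, by \eqref{winding} below.

\begin{definition}
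Suppose $L(A,1)\neq0$, so that $A(\Q)$ and $\Sha(A)$ are finite \cite{KL}. We say that $\BSD(A,\p)$ holds if
\[\ord_\p\Lalg(A)=\len_\p\Sha(A)+\sum_\ell\len_\p\Phi_\ell(\F_\ell).\]
\end{definition}

Suppose that $A(\R)$ is connected, and that for all $\p\mid p$ the representation $A[\p]$ is irreducible and $\BSD(A,\p)$ holds. Taking norms, we see that the two sides of \eqref{bsd} have the same $p$-adic valuation.

\subsection{The surface $J_0(23)$}\label{sec:J}
We use the following facts; see \cite{Mazur,FLSSSW}, and \cite{KS1} for the last.
\begin{enumerate}
\item[(J1)] The curve \eqref{X23} has the model $y^2+(x^3+x+1)y=-2x^5-3x^2+2x-2$, which is smooth over $\Z_2$. We have $a_2^2+a_2-1=0$. Thus $J_{\F_2}$ is ordinary and has $11$ rational points, and its quadratic twist has $5$.
\item[(J2)] $\Q(J[2])$ is the splitting field of $x^3-x+1$, whose discriminant is $-23$.
\item[(J3)] The equation \eqref{X23} is a stable model over $\Z_{23}$. The reduction of $J$ at $23$ is totally toric, with geometric component group of order $11$.
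\item[(J4)] $J(\Q)\simeq\Z/11\Z$, $\Sha(J)=0$, and $L(J,1)/\Omega_J=1/11$.
\end{enumerate}

Let $A$ be admissible, let $\cO_2=\cO\otimes\Z_2$, and let $T$ be the $2$-adic Tate module of $A$. Over $\Q_2$ there is an exact sequence $0\to T^\mult\to T\to T^\et\to0$ whose outer terms are free of rank one over $\cO_2$. The quotient $T^\et$ is unramified, and Frobenius acts on it by the unit root $\alpha$ of $X^2-a_2X+2$.

\begin{lemma}\label{basic}
Let $A$ be admissible.
\begin{enumerate}
\item $A[2]$ is absolutely irreducible.
\item $T$ is free of rank one over $\cO_2[\Gal(\CC/\R)]$, and $A(\R)$ is connected.
\item The common image $\bar\alpha$ of $\alpha$ and $a_2$ in $\F_4$ does not lie in $\F_2$.
\item $\End_\Q(A)=\cO$. If $A$ is semistable, then $\End_{\bar\Q}(A)=\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (J2), the image of $G_\Q$ in $\SL_2(\F_4)$ is $S_3$, which gives (1). Complex conjugation acts non-trivially, so $A[2]$ is free over $\F_4[\Gal(\CC/\R)]$. Nakayama's lemma shows that $T$ is free, and then $\pi_0(A(\R))=H^1(\R,T)=0$. Since $x^3-x+1$ is irreducible modulo $2$, the Frobenius at $2$ has order $3$ on $A[2]$. This gives (3).

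In particular $a_2\notin\Z$, so the Frobenius endomorphism of $A_{\F_2}$ has four distinct eigenvalues. Hence $\End_\Q(A)$ is commutative. Its elements are therefore $\cO$-linear, and by (1) they act on $T$ by scalars. So $\End_\Q(A)=\cO$. The endomorphisms of a semistable abelian variety are defined over an extension unramified at all finite primes \cite{RibetEnd}, which in our case must be $\Q$.
\end{proof}

\subsection{Modular parametrizations}
Let $\phi$ generate the rank one $\cO$-module of homomorphisms $\phi\colon J_0(N)\to A$ over $\Q$ such that $\phi\circ T_n=a_n\phi$ for all $n$. Then $\phi^*\omega=\kappa\cdot2\pi if(z)\,dz$ for some $\kappa\in K^\times$. For $r\in\Q$, the path $\{r,\infty\}$ defines a class in $H_1(X_0(N),\Q)$ by the Manin--Drinfeld theorem. We write $[r]\in H_1(A(\CC),\Q)$ for its image under $\phi$. Thus
\begin{equation}\label{winding}
[0]=-\kappa\,\Lalg(A)\,\delta.
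\end{equation}

\begin{lemma}\label{manin}
Suppose $p^2\nmid N$ and $A[\p]$ is irreducible for all $\p\mid p$. If $p=2$, suppose also that $A$ is admissible. Then the map $J_0(N)\otimes\cO\to A$ induced by $\phi$ is surjective on $p$-adic Tate modules, and $\kappa$ is a unit at every $\p\mid p$.
\end{lemma}

\begin{proof}
The image in $T_\p A/\p\simeq A[\p]$ is a subrepresentation. It is non-zero, since otherwise $\phi$ would be divisible by a generator of $\p$. This proves the first claim.

The cotangent space of the N\'eron model of $J_0(N)$ over $\Z_p$ consists of the cusp forms that are integral at $\infty$ and, if $p\mid N$, at $w_p\infty$ \cite[\S2]{MazurIsog}. After tensoring with $\cO$, this lattice contains $f$ as a primitive vector, since $a_1=1$ and $w_pf=\pm f$. So it suffices to show that $J_0(N)\otimes\cO\to A$ is surjective on Lie algebras of N\'eron models over $\Z_p$. For odd $p$ this is \cite[Cor.~1.1]{MazurIsog}, because $J_0(N)$ is semistable at $p$ and the kernel has component group of order prime to $p$.

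Let $p=2$. The map of $2$-divisible groups factors through the localization $\mathcal G$ of $J_0(N)[2^\infty]\otimes\cO$ at the maximal ideal $(2,T_n-a_n)$ of the Hecke algebra. By the Eichler--Shimura relation, $\mathcal G$ is ordinary, and the only eigenvalue of Frobenius on $\mathcal G^\et[2]$ is $\bar\alpha$. Frobenius also has the eigenvalue $\bar\alpha^{-1}\neq\bar\alpha$ on $A[2]$, so the surjection $T(\mathcal G)\to A[2]$ does not factor through $T(\mathcal G^\et)$. Hence $T(\mathcal G^\mult)\to T^\mult$ is non-zero modulo $2$, and is therefore surjective. A map of $2$-divisible groups of multiplicative type that is surjective on Tate modules is surjective on Lie algebras.
\end{proof}

\section{The prime $2$}\label{sec:two}

In this section $A$ is admissible, and $\Sigma$ is the set of primes dividing its level $N$. So $23\in\Sigma$ and $2\notin\Sigma$. We make each construction for both $A$ and $J$, with the same set $\Sigma$. Conjugating the action of $\cO$ on $J$ does not change the isomorphism class of $J[2]$, which has a model over $\F_2$. By Lemma \ref{basic}(3), we may therefore assume that $A$ and $J$ have the same $\bar\alpha$.

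Let $\Q_\infty$ be the cyclotomic $\Z_2$-extension of $\Q$, with Galois group $\Gamma=\Z_2^\times/\{\pm1\}$, and let $\Lambda=\cO_2[[\Gamma]]$. Write $\gamma_a\in\Gamma$ for the class of $a$, and $F(1)$ for the value of $F\in\Lambda$ at the trivial character. We write $F\sim G$ if $F\equiv uG\pmod{2\Lambda}$ for some $u\in\Lambda^\times$. For $\ell\in\Sigma$, put
\[E_\ell=P_\ell(\ell^{-1}\gamma_\ell)\in\Lambda.\]
This is non-zero modulo $2$.

\subsection{A congruence of $2$-adic $L$-functions}
On a modular curve $X_0(M)$ of odd level, all $r\in\Z[1/2]$ define the same cusp. So for such $r$, the class
\begin{equation}\label{closed}
(T_2-3)\{r,\infty\}=\{2r,r\}+\{r/2,r\}+\{(r+1)/2,r\}
\end{equation}
lies in $H_1(X_0(M),\Z)$. Since $a_2-3$ is a unit in $\cO_2$, we get $[r]\in T$. Complex conjugation sends $[r]$ to $[-r]$, so we may define $\cL_A\in\Lambda$ by
\begin{equation}\label{measure}
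\cL_A\cdot\delta=\varprojlim_n\sum_{a\in(\Z/2^n\Z)^\times}\Bigl(\alpha^{-n}\bigl[a/2^n\bigr]-\alpha^{-n-1}\bigl[a/2^{n-1}\bigr]\Bigr)\gamma_a^{-1}.
\end{equation}
Up to a constant, this is the usual $2$-adic $L$-function of $f$ \cite{MTT}. We have $\cL_A(1)\delta=(1-\alpha^{-1})^2[0]$. By \eqref{winding} and Lemmas \ref{basic} and \ref{manin},
\begin{equation}\label{interp}
\ord_2\cL_A(1)=\ord_2\Lalg(A).
\end{equation}
Put $\cL_A^\Sigma=\cL_A\prod_{\ell\in\Sigma}E_\ell$.

\begin{proposition}\label{analytic}
We have $\cL_A^\Sigma\sim\cL_J^\Sigma$.
\end{proposition}

\begin{proof}
Let $M=N\prod_{\ell\in\Sigma}\ell^2$. Deleting from $f$ the coefficients $a_n$ with $n$ divisible by a prime of $\Sigma$ gives a form $f^\Sigma$ of level $M$, which is an eigenform for all Hecke operators. The forms obtained in this way from $A$ and $J$ are congruent modulo $2$. Let $\m$ be the corresponding maximal ideal in the Hecke algebra of level $M$ over $\cO_2$, and let $H=H_1(X_0(M),\cO_2)$.

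We first check that $H/\m H$ has dimension at most $2$ over $\F_4$. It is dual to $V=(J_0(M)[2]\otimes\F_4)[\m]$, which is a sum of copies of $J[2]$ by \cite{BLR}. The number of copies is the dimension of the $\bar\alpha$-eigenspace of the Frobenius at $2$. The $2$-divisible group of $J_0(M)$ is ordinary at $\m$, and by duality the only eigenvalue of Frobenius on the $2$-torsion of its multiplicative part is $\bar\alpha^{-1}$. So the $\bar\alpha$-eigenspace of $V$ injects into $(J_0(M)(\bar\F_2)[2]\otimes\F_4)[\m]$. The map $d\log$ embeds $J_0(M)(\bar\F_2)[2]\otimes\bar\F_2$ in the space of weight $2$ cusp forms over $\bar\F_2$, compatibly with Hecke operators \cite[II.14]{Mazur}. An eigenform is determined up to scalar by its eigenvalues, so there is at most one copy.

Write $\prod_{\ell\in\Sigma}P_\ell(\ell^{-s})=\sum_eb_ee^{-s}$, and let $\pi_e\colon J_0(M)\to J_0(N)$ be induced by $z\mapsto ez$. Put
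\[\psi_A=\sum_e b_ee^{-1}\,\phi\circ\pi_e\in\Hom(J_0(M),A)\otimes\Z_{(2)}.\]
Then $\psi_A^*\omega=\kappa\cdot2\pi if^\Sigma(z)\,dz$. It follows that the induced map $\bar\psi_A\colon H\to T/2T=A[2]$ kills $\m H$. It also follows that $\psi_A$ is not divisible by $2$, since $\kappa$ is a unit and N\'eron differentials on $J_0(M)$ have integral Fourier coefficients. So $\bar\psi_A$ is non-zero, and it is surjective because $A[2]$ is irreducible. Hence it gives an isomorphism $H/\m H\simeq A[2]$. The same holds for $J$, so there is an isomorphism of Galois modules $\theta\colon A[2]\to J[2]$ with $\theta\bar\psi_A=\bar\psi_J$.

We have $\psi_A\{r,\infty\}=\sum_eb_ee^{-1}[er]$. Using these symbols in place of $[r]$ in \eqref{measure} therefore gives $\cL_A^\Sigma\cdot\delta$. By \eqref{closed}, the map $\theta$ sends $\psi_A\{r,\infty\}$ to $\psi_J\{r,\infty\}$ modulo $2$, for all $r\in\Z[1/2]$. By Lemma \ref{basic}(2), the reduction of $\delta$ spans the line fixed by complex conjugation, and $\theta$ matches these lines in $A[2]$ and $J[2]$. The proposition follows.
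\end{proof}

\subsection{A congruence of Selmer groups}
Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S=\Sigma\cup\{2,\infty\}$. Let $W=A[2^\infty]$, and let $\bW$ be the module of continuous functions $\Gamma\to W$. By Shapiro's lemma, the cohomology of $\bW$ over $\Q$ is that of $W$ over $\Q_\infty$. As a $\Lambda$-module, $\bW$ is the sum of two copies of the Pontryagin dual $\Lambda^\vee$.

For an ideal $I$ of $\Lambda$, the module $B=\bW[I]$ has a $G_{\Q_2}$-quotient $B^\et$ coming from $T^\et$. Define
\[\Sel^\Sigma(B)=\ker\bigl(H^1(G_S,B)\to H^1(\Q_2,B^\et)\bigr).\]
The augmentation ideal gives $B=W$, and the maximal ideal gives $B=A[2]$. Let $X_A^\Sigma=\Sel^\Sigma(\bW)^\vee$.

\begin{proposition}\label{algebraic}
The module $X_A^\Sigma$ is the cokernel of a square matrix over $\Lambda$. Its determinant $D_A$ satisfies
\[D_A\sim D_J\qquad\text{and}\qquad\ord_2D_A(1)=\len_{\cO_2}\Sel^\Sigma(W),\]
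where both sides of the last equation may be infinite.
\end{proposition}

\begin{proof}
Consider the complex of continuous cochains
\[C(B)=\mathrm{Cone}\bigl(C^\bullet(G_S,B)\to C^\bullet(\Q_2,B^\et)\bigr)[-1].\]
We have $C(\bW[I])=C(\bW)[I]$. Since $\bar\alpha\neq1$, we have $H^0(\Q_2,B^\et)=0$, and so $H^1(C(B))=\Sel^\Sigma(B)$.

Take $B=A[2]$. Then $H^0(G_S,B)=0$. For $i\geq3$ we have $H^i(G_S,B)=H^i(\R,B)=0$, by Lemma \ref{basic}(2). Local duality gives $H^2(\Q_2,B^\et)=0$. So $C(B)$ has cohomology only in degrees $1$ and $2$. Tate's Euler characteristic formulas give
\[\dim H^1(G_S,B)-\dim H^2(G_S,B)=1=\dim H^1(\Q_2,B^\et),\]
so these two cohomology groups have the same dimension, say $n$.

Now $C(\bW)$ is a bounded below complex of injective $\Lambda$-modules, supported at the maximal ideal. It is homotopy equivalent to a minimal such complex, whose differentials vanish on socles. By the previous paragraph, the minimal complex is $(\Lambda^\vee)^n\to(\Lambda^\vee)^n$, in degrees $1$ and $2$. Dualizing gives a square presentation of $X_A^\Sigma$, and shows that $X_A^\Sigma/IX_A^\Sigma$ is dual to $\Sel^\Sigma(\bW[I])$ for every $I$. Thus $D_A$ generates the Fitting ideal of this dual over $\Lambda/I$.

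Taking $I$ to be the augmentation ideal gives the formula for $D_A(1)$. For $I=2\Lambda$, the group $\Sel^\Sigma(\bW[2])$ depends only on $A[2]$ and its quotient $A[2]^\et$. This is the quotient by the $\bar\alpha^{-1}$-eigenline of Frobenius, so it is the same for $A$ and $J$. Hence $D_A\sim D_J$.
\end{proof}

The next three lemmas follow arguments of Greenberg \cite{Greenberg}.

\begin{lemma}\label{compare}
There are exact sequences
\begin{gather*}
0\to\Sel_{2^\infty}(A)\to\Sel^\Sigma(W)\to\bigoplus_{\ell\in\Sigma}H^1(\Q_\ell,W),\\
0\to\Sel_{2^\infty}(A/\Q_\infty)\to\Sel^\Sigma(\bW)\to\bigoplus_{\ell\in\Sigma}H^1(\Q_\ell,\bW).
\end{gather*}
\end{lemma}

\begin{proof}
The local Kummer images vanish at odd primes, and $H^1(\R,W)=0$. It remains to show, for $F/\Q_2$ finite and totally ramified, that the Kummer image in $H^1(F,W)$ is the subgroup $H^1(F,W^\mult)$. Since $A(\F_2)$ has odd order, the Kummer image comes from the formal group, and so lies in this subgroup. Both groups have $\cO_2$-corank $[F:\Q_2]$. The larger one is divisible, since $H^2(F,W^\mult[2])$ is dual to $H^0(F,A[2]^\et)=0$. So they are equal.
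\end{proof}

\begin{lemma}\label{value}
We have $D_A(1)\neq0$ if and only if $\Sel_{2^\infty}(A)$ is finite. In that case,
\[\ord_2D_A(1)=\len_2\Sha(A)+\sum_{\ell\in\Sigma}\bigl(\len_2\Phi_\ell(\F_\ell)+\ord_2E_\ell(1)\bigr).\]
\end{lemma}

\begin{proof}
The group $H^1(\Q_\ell,W)$ is dual to the $2$-primary part of $\cA(\F_\ell)$, and $\#\cA(\F_\ell)=c_\ell(A)\,\ell^2\Nm P_\ell(\ell^{-1})$. So its length is $\len_2\Phi_\ell(\F_\ell)+\ord_2E_\ell(1)$, which is finite. The first claim now follows from Proposition \ref{algebraic} and Lemma \ref{compare}.

If $\Sel_{2^\infty}(A)$ is finite, then it equals $\Sha(A)[2^\infty]$. Moreover $\varprojlim\Sel_{2^n}(A)=0$, since $A(\Q)[2]=0$. By Poitou--Tate duality, the first sequence of Lemma \ref{compare} is then exact on the right as well.
\end{proof}

For $\ell\in\Sigma$, the dual of $H^1(\Q_\ell,\bW)$ is finitely generated over $\cO_2$, with characteristic ideal $(E_\ell)$. This is \cite[Prop.~2.4]{GV}, whose proof applies without change at $2$. Here we let $\Gamma$ act on duals contragrediently. Nothing depends on this convention, because the involution $\gamma\mapsto\gamma^{-1}$ of $\Lambda$ preserves both $F(1)$ and the class of $F$ under $\sim$.

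\begin{lemma}\label{mu}
Neither $D_J$ nor $D_A$ is divisible by $2$.
\end{lemma}

\begin{proof}
Take $W=J[2^\infty]$. A $\Gamma$-invariant class in $\Sel_{2^\infty}(J/\Q_\infty)$ comes from a class in $\Sel^\Sigma(W)$. At $\ell\in\Sigma$ this class dies in an unramified extension, so it lies in $H^1(\F_\ell,W^{I_\ell})$. The order of that group is the $2$-part of $c_\ell(J)$, which is $1$ by (J3). So the class lies in $\Sel_{2^\infty}(J)$, which vanishes by (J4).

As $\Gamma$ is a pro-$2$ group, we conclude that $\Sel_{2^\infty}(J/\Q_\infty)=0$. By Lemma \ref{compare}, the module $X_J^\Sigma$ is finitely generated over $\cO_2$, and so $2\nmid D_J$. The claim for $D_A$ follows from Proposition \ref{algebraic}.
\end{proof}

\subsection{Proof of Theorem \ref{two}}
We use Kato's divisibility with $2$ inverted. Unlike the integral version, it holds at every good ordinary prime.

\begin{theorem}[{\cite[Thm.~17.4(1),(2)]{Kato}}]\label{kato}
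The dual of $\Sel_{2^\infty}(A/\Q_\infty)$ is a torsion $\Lambda$-module, and its characteristic power series divides $\cL_A$ in $\Lambda[1/2]$.
\end{theorem}

Kato works over $\Q(\mu_{2^\infty})$. The statement over $\Q_\infty$ follows by taking the part fixed by complex conjugation.

\begin{proof}[Proof of Theorem \ref{two}]
By Lemma \ref{compare} and Theorem \ref{kato}, the characteristic power series $D_A$ of $X^\Sigma_A$ divides $\cL_A^\Sigma$ in $\Lambda[1/2]$. Since $2$ is a prime element of $\Lambda$ that does not divide $D_A$, we have
\[\cL_A^\Sigma=u_AD_A\qquad\text{with }u_A\in\Lambda.\]
Likewise $\cL_J^\Sigma=u_JD_J$. By (J4), $\Lalg(J)$ is a $2$-adic unit and $\Sha(J)=0$. So \eqref{interp} and Lemma \ref{value} show that $u_J(1)$ is a unit, and hence $u_J\in\Lambda^\times$.

Propositions \ref{analytic} and \ref{algebraic} give $u_AD_A\sim D_A$. Since $\Lambda/2\Lambda$ is a domain and $2\nmid D_A$, it follows that $u_A\in\Lambda^\times$. Evaluating at the trivial character, we get
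\[\ord_2\Lalg(A)+\sum_{\ell\in\Sigma}\ord_2E_\ell(1)=\ord_2D_A(1).\]
By Lemma \ref{value}, $\Lalg(A)\neq0$ if and only if $\Sel_{2^\infty}(A)$ is finite, and in that case $\BSD(A,2)$ holds. Since $A(\R)$ is connected and $A[2]$ is irreducible, this proves the theorem.
\end{proof}

\section{Prime twists and the odd primes}\label{sec:odd}

\subsection{Choosing the twist}
In this subsection $A$ is admissible and semistable. So $N$ is odd and squarefree, and $a_\ell=\pm1$ for $\ell\mid N$.

Ono and Skinner \cite{OS} found non-vanishing twists by reducing forms of half-integral weight modulo $2$. To get twists by a single prime we also use the trace identity for $\SL_2$. Bella\"iche \cite{Bellaiche} has proved general results of this kind on prime coefficients of modular forms modulo $p$.

\begin{proposition}\label{nonvanishing}
There is a set of primes $q\nmid N$ of positive density such that $q\equiv3\pmod4$, $L(A_{-q},1)>0$, and $\left(\frac{-q}{\ell}\right)=-a_\ell$ for all $\ell\mid N$.
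\end{proposition}

\begin{proof}
Kohnen \cite{Kohnen1}, \cite[Cor.~1]{Kohnen2} attaches to $f$ a non-zero cusp form of weight $3/2$ on $\Gamma_0(4N)$, whose coefficients $b(n)$ we may take in $\cO$. We have $b(n)=0$ if $n\equiv1,2\pmod4$, or if $\left(\frac{-n}{\ell}\right)=a_\ell$ for some $\ell\mid N$. If $-n$ is a fundamental discriminant with $\left(\frac{-n}{\ell}\right)=-a_\ell$ for all $\ell\mid N$, then $L(f\otimes\chi_{-n},1)$ is a positive multiple of $b(n)^2$ in each real embedding of $K$. So it suffices to show that $b(q)\neq0$ for a set of primes of positive density.

The twists just described have root number $+1$. By Friedberg--Hoffstein \cite[Thm.~B]{FH}, we therefore have $b(n)\neq0$ for some $n$ prime to $2N$. Delete the coefficients with $(n,2N)>1$, and divide by a power of $2$ so that the remaining ones are integral and not all divisible by $2$. Multiplying by $\sum_{n\in\Z}e^{2\pi in^2z}\equiv1\pmod2$ gives a weight $2$ cusp form on $\Gamma_0(N')$, where $N'$ divides a power of $2N$. Its reduction $G$ modulo $2$ is non-zero, and $a_n(G)\neq0$ implies that $(n,2N)=1$ and $b(n)\neq0$.

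Let $R$ be the $\F_4$-algebra generated by the $T_n$ with $(n,2N)=1$, acting on the reductions of such cusp forms. The linear form $\lambda(t)=a_1(tG)$ on $R$ satisfies $\lambda(T_n)=a_n(G)$. So $\lambda\neq0$, while $\lambda(1)=0$ because $b(1)=0$. The traces of the Galois representations of level $N'$ give a continuous class function $\tau\colon G_\Q\to R$ with $\tau(\mathrm{Frob}_q)=T_q$ for $q\nmid2N$. Their determinant is trivial modulo $2$, so
\[\tau(g)\tau(h)=\tau(gh)+\tau(gh^{-1}).\]
Hence $R$ is spanned as a vector space by $1$ and the values of $\tau$. It follows that $\lambda(\tau(g))\neq0$ for some $g$. By the Chebotarev density theorem, $a_q(G)\neq0$ for a set of primes $q$ of positive density.
\end{proof}

\begin{lemma}\label{anomalous}
The primes $q$ dividing $\Nm(a_q^2-1)$ have density $0$.
\end{lemma}

\begin{proof}
For such a prime, the Weil bound gives $\Nm(a_q\pm1)=kq$ for some sign and some integer $k$ with $|k|\leq9$. We have $\End_{\bar\Q}(A)=\cO$, and $A$ has toric reduction at $23$. By Ribet \cite{RibetRM}, the image of $G_\Q$ on $T$ is therefore open in $\{g\in\GL_2(\cO_2):\det g\in\Z_2^\times\}$. Each equation $\Nm(\mathrm{tr}\,g\pm1)=k\det g$ defines a proper subvariety of the corresponding connected algebraic group, hence a closed set of measure zero. The lemma follows from the Chebotarev density theorem.
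\end{proof}

\subsection{The odd primes}
Now let $A/\Q$ be any RM surface with $\End_\Q(A)=\cO$ and $L(A,1)\neq0$, with newform $f$ of level $N$. Let $p$ be odd. We state the two results we need in this setting. The first builds on \cite{Kato,SU}.

\begin{theorem}[{Skinner \cite[Thm.~B]{Skinner}}]\label{skinner}
Suppose that $a_p\notin\p$, and that $a_p=-1$ if $p\mid N$. Suppose that $A[\p]$ is irreducible and is ramified at some prime $\ell\neq p$ with $\ell\,\|\,N$. Then the valuation at $\p$ of $L(f,1)/(-2\pi i\Omega_f^+)$ is the length of $\Sel_{\p^\infty}(A)$ plus the lengths of the local Tamagawa factors at $\p$. Here $\Omega_f^+$ is the canonical period of $f$.
\end{theorem}

\begin{theorem}[{Fouquet--Wan \cite[Thms.~1.1, 1.7]{FW}}]\label{fw}
Suppose that $A[\p]$ is absolutely irreducible and is ramified at some prime $\ell\neq p$ with $\ell\,\|\,N$ and $a_\ell=-1$. Suppose that the semisimplification of $A[\p]|_{G_{\Q_p}}$ is not of the form $\chi\oplus\chi$ or $\chi\oplus\chi\bar\varepsilon$, where $\bar\varepsilon$ is the mod $p$ cyclotomic character. Then Kato's main conjecture \cite[Conj.~12.10]{Kato} holds for $f$ at $\p$.
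\end{theorem}

\begin{lemma}\label{odd}
Suppose that $A[\p']$ is irreducible for all $\p'\mid p$, and that all $c_\ell(A)$ are prime to $p$. Under the hypotheses of either Theorem \ref{skinner} or Theorem \ref{fw}, $\BSD(A,\p)$ holds.
\end{lemma}

\begin{proof}
We must show that $\ord_\p\Lalg(A)=\len_\p\Sha(A)$.

In the first case $p^2\nmid N$, and we only need to compare periods. The plus part of the class of $2\pi if(z)\,dz$ is $(\Omega/\kappa)\xi$, where $\xi$ sends a cycle to the $\delta$-coordinate of its image under $\phi$. By Lemma \ref{manin}, $\kappa$ is a unit at $\p$ and $H_1(X_0(N),\cO)$ surjects onto $A[\p]$. So does $H_1(\Gamma_1(N),\cO)$, because its image in $H_1(X_0(N),\cO_\p)$ has Eisenstein cokernel. Hence $\xi$ is a primitive class at $\p$, which means that $\Omega$ and $2\pi i\Omega_f^+$ agree up to a unit at $\p$.

In the second case we use the usual descent \cite[\S14]{Kato}. Write $T_\p=T_\p A$ and $H^i=H^i(\Z[1/p],j_*T_\p)$. Specializing Kato's zeta element gives a class $z$ such that $\exp^*(z)$ is a unit times $P_p(p^{-1})\Lalg(A)\omega$ \cite[Thm.~12.5]{Kato}. The main conjecture gives $\len H^1/\cO_\p z=\len H^2$. Since the Tamagawa numbers are prime to $p$, Poitou--Tate duality gives an exact sequence
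\[0\to H^1\to\Hom_\cO(A(\Q_p),\cO_\p)\to\Sha(A)[\p^\infty]^\vee\to H^2\to A(\Q_p)[\p^\infty]^\vee\to0,\]
in which $z$ maps to $x\mapsto\langle\exp^*z,\log x\rangle$.

Let $t$ be the length of $A(\Q_p)[\p^\infty]$. The logarithm identifies the kernel of reduction in $A(\Q_p)$ with $p\Lie(\cA_{\Z_p})$, and $\len_\p\cA(\F_p)=\ord_\p(pP_p(p^{-1}))$. So the $\p$-part of $\log A(\Q_p)$ is $\p^mv$, where $m=t-\ord_\p P_p(p^{-1})$. Hence the image of $z$ has colength $\ord_\p\Lalg(A)+t$ in the second term of the sequence. Taking the alternating sum of lengths gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twists}]
Let $q>3$ be a prime as in Proposition \ref{nonvanishing} that does not divide $\Nm(a_q^2-1)$. By Lemma \ref{anomalous}, these primes have positive density. Put $A'=A_{-q}$. It is admissible, so $\BSD(A',2)$ holds by Section \ref{sec:two}.

The newform of $A'$ has level $Nq^2$, and its coefficient at each $\ell\mid N$ is $-1$. So Frobenius acts by $-1$ on $\Phi_\ell$, and $c_\ell(A')$ is a power of $2$. The same is true of $c_q(A')$, since $A'$ acquires good reduction over a tame quadratic extension. For each odd $\p$, the representation $A'[\p]$ is irreducible, hence absolutely irreducible because it is odd. It is ramified at some $\ell\mid N$ with $\ell\neq p$. We check that Lemma \ref{odd} applies in each of three cases.

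If $p\neq q$ and $a_p\notin\p$, then the hypotheses of Theorem \ref{skinner} hold. This includes all $p\mid N$.

If $a_p\in\p$, then $p\nmid N$, and $A[\p]|_{G_{\Q_p}}$ is absolutely irreducible by a theorem of Fontaine \cite[Thm.~2.6]{Edixhoven}. The same holds for $A'$, so the hypotheses of Theorem \ref{fw} hold.

If $p=q$ and $a_q\notin\p$, then the two characters occurring in $A'[\p]|_{G_{\Q_q}}$ have ratio $\bar\varepsilon\nu^{-2}$, where $\nu$ is unramified and sends Frobenius to $a_q$. This ratio is not $1$ or $\bar\varepsilon^{-1}$, since $q>3$. It is not $\bar\varepsilon$, since $a_q^2\not\equiv1\pmod\p$. So the hypotheses of Theorem \ref{fw} hold again.

Thus $\BSD(A',\p)$ holds for all $\p$. The two sides of \eqref{bsd} are positive rational numbers with the same valuation at every prime, so they are equal.
\end{proof}

\section{Deformations of $J_0(23)$}\label{sec:family}

\subsection{A family with constant $2$-torsion}
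Let $\mathcal M/\Q$ be the moduli stack of RM surfaces $A$ with an $\cO$-linear isomorphism $A[2]\simeq J[2]$ respecting the Weil pairings. Let $\Delta=\ker(\SL_2(\cO)\to\SL_2(\F_4))$. Its only elements of finite order are $\pm1$. So $\mathcal M$ is a $\mu_2$-gerbe over its coarse space $M$, which is a smooth surface with $\pi_1(M(\CC))=\Delta/\{\pm1\}$. Let $M^\circ\subset M$ be the open set of Jacobians, and let $x_0\in M^\circ(\Q)$ be the point given by $J$.

Hirzebruch \cite{Hirzebruch} and Shepherd-Barron--Taylor \cite[\S\S2--3]{SBT} show that $M^\circ$ is isomorphic to an open subset of a smooth cubic surface $Y/\Q$. It is the twist of the Clebsch surface $\sum_{i=1}^5y_i=\sum_{i=1}^5y_i^3=0$ by the representation $G_\Q\to\SL_2(\F_4)\simeq A_5$ on $J[2]$. Over $K$ it has a Galois-stable set of six disjoint lines. Since it also has a rational point, it is rational over $K$. We modify the parametrization in \cite{SBT} so that it passes through $x_0$.

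\begin{lemma}\label{param}
There are an open set $U\subset\mathbb A^4_\Q$, a point $u_0\in U(\Q)$, and a dominant morphism $\pi\colon U\to M^\circ$ with geometrically irreducible generic fiber, such that $\pi(u_0)=x_0$.
\end{lemma}

\begin{proof}
The fourfold $X=\mathrm{Res}_{K/\Q}Y_K$ is rational over $\Q$. Let $\sigma\colon X\dashrightarrow Y$ send a pair of points to the third point of $Y$ on the line through them. Its geometric generic fiber is birational to $Y$, hence irreducible. For general $u_0\in X(\Q)$, the line through $x_0$ and $\sigma(u_0)$ meets $Y$ in three distinct points. Let $z\in Y(\Q)$ be the third. Projection from $z$ has degree $2$, and defines a birational involution $\iota$ of $Y$ which is regular at $\sigma(u_0)$ and sends it to $x_0$. Take $\pi=\iota\circ\sigma$ on a small neighborhood $U$ of $u_0$.
\end{proof}

A rational point of $M$ need not come from a surface over $\Q$. The next result shows that there is no such obstruction along $\pi$.

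\begin{proposition}\label{family}
After shrinking $U$ around $u_0$, there is a family of genus $2$ curves $C_u\colon y^2=F_u(x)$ over $U$, with $C_{u_0}$ given by \eqref{X23}, whose Jacobians define a lift of $\pi$ to $\mathcal M$. For every odd $\p$, the geometric monodromy group of the $\p$-torsion in this family is $\SL_2(\cO/\p)$.
\end{proposition}

\begin{proof}
Let $\beta\in\Br(M)$ be the class of the gerbe. We claim that $\pi^*\beta$ is unramified at every discrete valuation of $\Q(U)$ that is trivial on $\Q$. Let $F$ be the completion, and let $B/\bar F$ represent the resulting point of $M(F)$. Since $\cO$ acts on the character group of the toric part of its semistable reduction, the toric rank is $0$ or $2$.

If the toric rank is $0$, then the point of $M$ extends to the valuation ring of $F$, and the claim is clear. If it is $2$, then the character group $P$ is free of rank one over $\cO$. The semilinear automorphisms of $B$ respecting all its structure form an extension of $\Gal(\bar F/F)$ by $\{\pm1\}$. They act $\cO$-linearly on $P$ and preserve the monodromy pairing, which is positive definite. So they act through $\{\pm1\}$, and the kernel of this action splits the extension. Thus $B$ descends to $F$, and $\pi^*\beta$ vanishes over $F$. This proves the claim.

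Since $U$ is rational, $\pi^*\beta$ comes from $\Br(\Q)$. It vanishes at $u_0$, so it is zero. Hence $\pi$ lifts to $\mathcal M$ near $u_0$. The fiber at $u_0$ is a quadratic twist of $J$, and after a constant twist it is $J$. By the Torelli theorem in genus $2$, we get a family of curves. Near $u_0$ it has an equation $y^2=F_u(x)$, and a constant change of coordinates makes $F_{u_0}$ the sextic in \eqref{X23}.

The generic fiber of $\pi$ is geometrically connected, so $\pi_1(U(\CC))$ surjects onto $\Delta/\{\pm1\}$. By strong approximation, the monodromy group modulo $\p$ generates $\SL_2(\cO/\p)$ together with $-1$. This group is perfect because $\#\cO/\p\geq5$, so the monodromy group is all of it.
\end{proof}

\subsection{Specialization}

\begin{proposition}\label{special}
Let $S$ be a finite set of primes, and let $Z\subsetneq M$ be closed. There is a Jacobian $A/\Q$ satisfying the hypotheses of Theorem \ref{twists}, whose moduli point is not in $Z$, and which has toric reduction at some prime outside $S$.
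\end{proposition}

\begin{proof}
Enlarge $S$ so that it contains $2$, $5$, $11$, and $23$. Let $E$ be the compositum of all number fields of degree at most $23^8$ that are unramified outside $S$. It is a number field, by Hermite's theorem. By Hilbert's irreducibility theorem with weak approximation \cite[Ch.~3]{Serre}, there are points $u\in U(\Q)$, arbitrarily close to $u_0$ in $U(\Q_2)\times U(\Q_{23})$, such that $\pi(u)\notin Z$ and
\begin{equation}\label{big}
\text{the image of $G_E$ on $\mathrm{Jac}(C_u)[\p]$ contains $\SL_2(\cO/\p)$ for all $\p\mid5\cdot11\cdot23$.}
\end{equation}
Take $u$ close enough that $C_u$ has a model over $\Z_2$ with the same reduction as the one in (J1). Also take it close enough that its stable model over $\Z_{23}$ has the same special fiber as \eqref{X23}, with nodes of the same thickness. Then $B=\mathrm{Jac}(C_u)$ is admissible, and it is totally toric at $23$ with geometric component group of order $11$.

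\emph{Semistability.} Let $\ell\neq2,23$. Inertia at $\ell$ acts trivially on $B[2]$, so its image on $T_2B$ is a procyclic pro-$2$ group. A generator has determinant $1$, and its eigenvalues are roots of unity congruent to $1$ modulo $2$. So they are both $1$ or both $-1$. Let $d\equiv1\pmod4$ be the squarefree integer whose prime factors are the $\ell$ for which they are $-1$. Then $A=B_d$ is semistable and admissible. It has $5$ or $11$ points over $\F_2$, and its geometric component group at $23$ has order $11$. It satisfies \eqref{big}, since the groups $\SL_2(\cO/\p)$ are perfect.

\emph{Irreducibility.} Suppose $A[\p]$ is reducible for some odd $\p$. Its two characters are unramified away from $p$, by semistability. By Fontaine's theorem, $A$ is ordinary or toric at $\p$, so one of the characters is also unramified at $p$. That character is trivial, and so $p$ divides $\#A(\F_2)$. Then $p$ is $5$ or $11$, contrary to \eqref{big}.

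\emph{Ramification.} If $p\neq2,11,23$, then $A[\p]$ is ramified at $23$, because $A$ is totally toric there and $\Phi_{23}[\p]=0$. If $p$ is $11$ or $23$, then $\Q(A[\p])$ has degree at most $23^8$, and it is not contained in $E$ by \eqref{big}. So it is ramified at a prime outside $S$. This prime is different from $p$, and $A$ has toric reduction there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the proper closed subsets $Z_1,Z_2,\dots$ of the $\Q$-scheme $M$. Apply Proposition \ref{special} repeatedly. At the $i$th step, take $Z=Z_i$, and let $S$ contain the bad primes of the surfaces already chosen. The resulting surfaces are Zariski dense in $M$. They have different sets of primes of potentially toric reduction, so they are pairwise non-isogenous over $\bar\Q$. Their geometric endomorphism ring is $\cO$, by Lemma \ref{basic}(4).

These properties are unchanged by twisting. Let $A^{(i)}$ be a twist of the $i$th surface given by Theorem \ref{twists}. It is the Jacobian of the twisted curve, and it satisfies \eqref{bsd}. Its group of rational points is finite, and it is trivial because every $A^{(i)}[\p]$ is irreducible.
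\end{proof}

\section{Examples}

The surfaces in Theorem \ref{main} come from Hilbert's irreducibility theorem, and we have not computed equations for them. The twists of $J$ itself give explicit illustrations of the two halves of the argument.

\begin{example}
Let $d\equiv1\pmod4$ be squarefree, and suppose that $x^3-x+1$ is irreducible modulo every prime $\ell\mid d$. For instance, $d$ may be $-3$, $13$, or $-39$. For $\ell\mid d$, the factor $E_\ell$ is a unit for $J$, since $a_\ell\equiv1\pmod2$, and it equals $1$ for $J_d$. The factors $E_{23}$ for $J$ and $J_d$ agree modulo $2$. As $\cL_J$ is a unit, Proposition \ref{analytic} shows that $\cL_{J_d}$ is a unit. So the Jacobian $J_d$ of
\[dy^2=(x^3-x+1)(x^3-8x^2+3x-7)\]
has $L(J_d,1)\neq0$, and by Theorem \ref{two} its Tate--Shafarevich group has odd order.
\end{example}

\begin{example}
The surface $J$ does not satisfy the hypotheses of Theorem \ref{twists}. It has a rational point of order $11$, and $J[23]$ is unramified away from $23$. The proof of Proposition \ref{special} shows that the hypotheses do hold at every $\p\nmid2\cdot11\cdot23$. So for a set of primes $q$ of positive density, \eqref{bsd} holds for $J_{-q}$ up to powers of $11$ and $23$. The deformation in Section \ref{sec:family} removes these two exceptional primes.
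\end{example}

\end{document}
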